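\documentclass[11pt,twoside]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}

\title{Coupling Functions for Domino Tilings of General Regions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The coupling function, or inverse Kasteleyn matrix, encodes the local statistics of a random domino tiling. Its limit has mostly been found from exact formulas, such as those for the Aztec diamond. We find this limit for general regions and every doubly periodic weighting, with or without a $q^{\mathrm{vol}}$ factor, wherever the limit shape has a tangent plane of non-frozen slope. The convergence of local statistics is proved for all non-degenerate periodic planar bipartite graphs. This establishes the conjecture of Cohn--Kenyon--Propp and Kenyon--Okounkov--Sheffield in the liquid phase, in the gaseous phase and on their interface.
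\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Terminology}
A domino tiling is a \emph{perfect matching} of a piece of the square lattice. Given positive edge weights on a finite graph, the \emph{dimer model} selects a perfect matching with probability proportional to the product of its weights. On a planar bipartite graph a matching is described by its \emph{height function}. On a large piece of a periodic graph, the rescaled height function is close to a deterministic \emph{limit shape} \cite{CKP,KOS,She,Kuc}.

The slopes of a limit shape lie in a polygon $N$. Slopes on $\partial N$ are \emph{frozen}. Each interior slope $u$ carries exactly one ergodic Gibbs measure $\mu_u$ \cite{She}, which is \emph{liquid} or \emph{gaseous} according to the decay of its correlations \cite{KOS}. The \emph{local statistics conjecture} says that near a point where the limit shape has slope $u$, the matching converges in law to $\mu_u$. It was made for dominos in \cite[Conjecture 13.5]{CKP} and for periodic graphs in \cite{KOS}.

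\subsection{Local asymptotics for special regions}
Probabilities of local events are minors of the inverse Kasteleyn matrix \cite{Ken97}, so one approach is to invert this matrix. Chhita and Young \cite{CY}, extending \cite{Hel}, did so for the Aztec diamond with the one-periodic weighting, the $q^{\mathrm{vol}}$ weighting and, for size $4m$, the two-periodic weighting. Local limits for the periodic cases were obtained in \cite{CJY,CJ,DK}, and for longer periods by Berggren \cite{Ber} and Berggren and Borodin \cite{BB}. Boutillier and de Tili\`ere \cite{BdT} then gave a formula for every weighting of the Aztec diamond. Recently Berggren, Borodin and George \cite{BBG} extended it to the astroidal zig-zag subgraphs of minimal periodic graphs, and proved the conjecture for those regions.

Less is known without a formula. Kenyon \cite{Ken00} treated Temperleyan regions, and Laslier \cite{Las} treated bounded perturbations of the boundary for lozenges. For general regions, Aggarwal \cite{Agg} proved the conjecture for uniform lozenge tilings, using a coupling with non-intersecting Bernoulli walks. To our knowledge, it has remained open on general regions for dominos, even with uniform weights, and for every model with a gaseous phase; see the introductions of \cite{BB,BBG}.

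\subsection{Purpose}
We prove the conjecture for all regions and all periodic weightings of non-degenerate periodic planar bipartite graphs (Theorem~\ref{thm:main}). The limit shape need only be differentiable at the point in question, with slope $u$ in the interior of $N$. The weights may vary slowly, and in particular may include a factor $q^{\mathrm{vol}}$ with $q=e^{c/n}$, where $n$ is the size of the region.

For dominos we also obtain the limit of the coupling function itself (Theorem~\ref{thm:coupling}):
\[
K_n^{-1}(w+x_n,b+x_n)\longrightarrow K_u^{-1}(w,b)\qquad\text{for all white $w$ and black $b$},
\]
where $x_n/n$ tends to the chosen point and $K_u^{-1}$ is the kernel of $\mu_u$. On the Aztec diamond this covers the three weightings of \cite{CY} in all sizes, as well as the product of $q^{\mathrm{vol}}$ with any doubly periodic weighting (Corollary~\ref{cor:aztec}).

\subsection{Estimating the inverse Kasteleyn matrix}
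In \cite{CY}, the entries of $K^{-1}$ at two boundary vertices are computed as ratios $Z(w,b)/Z$ of partition functions. The relations $KK^{-1}=K^{-1}K=I$ then give the other entries. We use this idea on a box inside the region, with an estimate in place of the computation.

Suppose the boundary heights of a box of size $R$ are within $o(R)$ of a plane. We bound $Z(w,b)/Z$ by its expected exponential rate, up to a factor $e^{o(R)}$. This rough bound is enough, because moving $w$ and $b$ to the boundary suppresses exponentially all frequencies away from a finite set. In the limit, the probability of a pattern is therefore a trigonometric polynomial in its position, and we show that it is constant. The outcome is that $\mu_u$ is the only Gibbs measure with asymptotic slope $u$, even when translation invariance is not assumed (Theorem~\ref{thm:liouville}).

\subsection{Details}
To apply this we need a \emph{local law}: flatness on the macroscopic scale persists down to the lattice scale (Theorem~\ref{thm:local}). Such a law, and the strategy of proving it scale by scale, are due to Aggarwal \cite{Agg} for lozenges. Our proof combines the Ahlswede--Daykin inequality with an improvement of flatness in the style of De Giorgi and Savin \cite{Sav}. Near gaseous slopes it also uses a regularity theorem of De Silva and Savin \cite{DS} and the doubling method of Ishii and Lions \cite{IL}.

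The bound on $Z(w,b)/Z$ borrows two combinatorial ideas. Short augmenting paths are found by expansion, as in Lyons and Nazarov \cite{LN}. Paths are exchanged between two superposed matchings, as in graphical condensation \cite{Kuo} and cluster swapping \cite{She}.

\subsection{Remarks about the hypotheses}
Frozen slopes have to be excluded. Colour $(x,y)\in\Z^2$ white when $x+y$ is even, and let $M_{\rm br}$ match each white vertex to its right neighbour. Let $M_*$ match $(j,j)$ to $(j,j-1)$ for every $j$, and agree with $M_{\rm br}$ elsewhere. Superposing any tiling with $M_{\rm br}$ produces paths whose white vertices advance by $(2,0)$ or $(1,\pm1)$. For $M_*$ there is one path and all its steps are $(1,1)$, so $M_*$ has no finite modification. Large regions cut out of $M_*$ therefore have an affine frozen limit shape, but their local limit at the origin is not translation invariant.

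Our theorems concern limits. They give no new formula at finite size and no rate of convergence.

\subsection{Overview of the Paper}
Section~\ref{sec:background} contains notation, quoted results and two partition function estimates, which are proved in the appendix. Section~\ref{sec:local} proves the local law. Section~\ref{sec:gibbs} identifies the Gibbs measures with an asymptotic slope. Section~\ref{sec:regions} states and proves the results for finite regions.

\section{Notation and Background Information}\label{sec:background}

Let $G$ be a connected simple bipartite graph, embedded in the plane with bounded faces. We assume that $\Z^2$ acts on $G$ by colour-preserving translations, with finite quotient. Let $\nu$ be positive periodic edge weights. We take $G$ to be \emph{non-degenerate}: every edge lies in a periodic perfect matching, and the polygon $N$ defined below has interior. The square and hexagonal lattices qualify, with any period. Constants $C,c>0$ may change from line to line.

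Fix a periodic perfect matching $M_0$, and a set of representatives of the vertices modulo $\Z^2$ that is closed under $M_0$. Write each vertex as $v=\bar v+[v]$, with $\bar v$ a representative and $[v]\in\Z^2$. We use $[v]$ as the position of $v$. Put $(x_1,x_2)^\perp=(-x_2,x_1)$ and $v^\perp=[v]^\perp$. For an edge $e$ with white end $w$ and black end $b$, put $d(e)=b^\perp-w^\perp$. We extend $d$ additively and $\nu$ multiplicatively to finite sets of edges.

A \emph{box} is a square with sides parallel to the axes, $|Q|$ is the area of $Q$, and $Q_r=[-r,r]^2$. For a matching $M$, let $M\cap Q$ be the set of its edges with white end in $Q$.

\subsection{Height functions}
The height function $h$ of $M$ is defined on faces. It increases by $1_M(e)-1_{M_0}(e)$ on crossing $e$ with the white end on the left. When integrating or rescaling, we replace $h$ by its mollification at unit scale, which is uniformly Lipschitz and differs from $h$ by $O(1)$. Set
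\[
\dev(r,p)=r^{-1}\sup_{x\in Q_r}|h(x)-h(0)-p\cdot x|.
\]

Height functions are the integer functions whose increment across each edge takes one of two prescribed consecutive values. Hence they are closed under maximum and minimum, and on a finite set of faces $\nu(h\vee g)\nu(h\wedge g)=\nu(h)\nu(g)$. By the Ahlswede--Daykin theorem \cite{AD}, the total weights of finite families of height functions satisfy
\begin{equation}\label{AD}
\nu(\cA)\,\nu(\cB)\le\nu(\cA\vee\cB)\,\nu(\cA\wedge\cB),
\end{equation}
where $\cA\vee\cB=\{h\vee g:h\in\cA,\ g\in\cB\}$, and similarly for $\wedge$.

Counting with signs the dimers that cross each horizontal and vertical line gives
\begin{equation}\label{flux}
d(M\cap Q)=\int_Q\nabla h+O(m)\qquad\text{for a box $Q$ of side $m$}.
\end{equation}
Suppose that each box in a row or column of $j$ such boxes satisfies $|d(M\cap Q)-|Q|u|\le s|Q|$. Telescoping the averages of $h$ over their common sides gives
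\begin{equation}\label{row}
\operatorname{osc}(h-u\cdot x)\le C\bigl(m+j(sm+1)\bigr)\qquad\text{on that row or column}.
\end{equation}

Let $N$ be the convex hull of the slopes of the $\Z^2$-periodic perfect matchings, let $N^\circ$ be its interior, and put $\cL=N^\circ\setminus\Z^2$. The average of a matching over a large box is close to a convex combination of periodic matchings. So every limit of rescaled height functions has gradient in $N$ almost everywhere.

\begin{lemma}\label{lem:glue}
\textup{(a)} If $\varphi$ is Lipschitz on $\R^2$ with $\nabla\varphi\in N$, then some height function, called a rounding of $\varphi$, is within $C_0$ of $\varphi$. Here $C_0$ depends only on $G$.

\textup{(b)} For compact $\cK\subset N^\circ$ there is $C$ with the following property. Let $\ell$ be affine with slope in $\cK$, let $m\ge1$, and let $Q\subset Q'$ be concentric boxes with boundaries at least $Cm$ apart. Let $h_1,h_2$ be height functions on $Q'\setminus Q$ with $|h_1-\ell|\le m$ on $\partial Q$ and $|h_2-\ell|\le m$ on $\partial Q'$. Then some height function on $Q'\setminus Q$ is within $Cm$ of $\ell$, equals $h_1$ near $\partial Q$, and equals $h_2$ near $\partial Q'$.
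\end{lemma}

\begin{proof}
(a) Let $g_i$ be height functions of periodic matchings whose slopes are the vertices of $N$. For a face $f$, the function $\lfloor\varphi(f)\rfloor+\min_i(g_i-g_i(f))$ is at most $\varphi+C$ everywhere and at least $\varphi-1$ at $f$. Take the supremum over $f$.

(b) Choose $\psi\ge0$ with $\nabla\ell\pm\nabla\psi\in N$, vanishing on a middle ring and attaining its maximum $m+C'$ near both boundaries, where $C'$ is large. Let $h_0$ be a rounding of $\ell$. Let $g^+$ be the maximum of $h_0$ and a rounding of $\ell+\psi-2C_0$. Let $g^-$ be the minimum of $h_0$ and a rounding of $\ell-\psi+2C_0$. Both equal $h_0$ on the ring. Use $(h_1\vee g^-)\wedge g^+$ inside the ring and $(h_2\vee g^-)\wedge g^+$ outside it.
\end{proof}

\subsection{Kasteleyn matrices and Gibbs measures}
Let $K(b,w)$ be the weights multiplied by periodic Kasteleyn signs. Let $D$ be a finite subgraph with a perfect matching that extends to a matching covering all vertices enclosed by cycles of $D$. Then $|\det K_D|$ is the partition function $Z(D)$ \cite{Kas}, and for edges $w_ib_i$ we have \cite{Ken97}
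\begin{equation}\label{det}
\mathbb P(w_1b_1,\dots,w_kb_k\in M)=\prod_iK(b_i,w_i)\,\det\bigl(K_D^{-1}(w_i,b_j)\bigr)_{i,j=1}^k.
\end{equation}
By Cramer's rule,
\begin{equation}\label{cramer}
|K_D^{-1}(w,b)|\le Z(D\setminus\{w,b\})/Z(D).
\end{equation}
A random matching is \emph{Gibbs} in a region if it covers the region and, given the heights off any finite set of faces there, its law is proportional to the weight.

For $\lambda\in(\mathbb C^*)^2$ put $K(\lambda)_{\bar b,\bar w}=\sum_{x\in\Z^2}K(\bar b+x,\bar w)\lambda^{x^\perp}$ and $P(\lambda)=\det K(\lambda)$. With $d\theta$ the uniform probability measure on $(\R/2\pi\Z)^2$, define
\[
F(B)=\int\log|P(e^{B+\ii\theta})|\,d\theta,\qquad \sigma(u)=\sup_{B\in\R^2}\bigl(B\cdot u-F(B)\bigr).
\]
For $u\in N^\circ$, let $\cH(u)$ be the compact set of maximizers, that is, the subdifferential of $\sigma$ at $u$. When $1/P(e^{B+\ii\theta})$ is integrable,
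\begin{equation}\label{green}
\Gamma_B(w,b)=\int\bigl(K(e^{B+\ii\theta})^{-1}\bigr)_{\bar w,\bar b}\,e^{(B+\ii\theta)\cdot(b^\perp-w^\perp)}\,d\theta
\end{equation}
satisfies $K\Gamma_B=\Gamma_BK=I$. We quote the following from \cite[Sections 2--5]{KOS} and \cite[Chapters 8--9]{She}.

\begin{itemize}
\item[(F1)] The function $\sigma$ is continuous on $N$, strictly convex on $N^\circ$, and smooth with positive definite Hessian on $\cL$. In particular $F$ is differentiable, with gradient $u$, at each point of $\cH(u)$.
\item[(F2)] The set $\cH(u)$ is either a point or the closure of a bounded open convex set of $B$ for which $P(e^{B+\ii\theta})$ has no zero. Only finitely many $\theta$ satisfy $P(e^{B+\ii\theta})=0$ for some $B\in\cH(u)$. For $u\in\Z^2$ they lie in $\{0,\pi\}^2$. For $u\in\cL$ they are two simple zeros, and $1/P$ is integrable.
\item[(F3)] For $u\in N^\circ$ there is a unique translation invariant ergodic Gibbs measure $\mu_u$ of slope $u$, and it is mixing. It satisfies \eqref{det} with a kernel $K_u^{-1}$, which is $\Gamma_B$ for any $B\in\cH(u)$ at which $1/P$ is integrable.
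\end{itemize}

A \emph{minimizer} on $Q_1$ is a function $H$ with $\nabla H\in N$ that minimizes $\int\sigma(\nabla H)$ among such functions with the same boundary values. We also quote \cite[Theorem 1.3]{DS}.

\begin{itemize}
\item[(F4)] A minimizer is $C^1$ in the interior, except on segments that reach $\partial Q_1$. Each segment is perpendicular to a side of $N$, and on it $H$ agrees with an affine function whose slope lies on that side.
\end{itemize}

\subsection{Partition function estimates}
At scale $R$, \emph{small boxes} are the boxes of a grid with mesh between $\sqrt R/2$ and $2\sqrt R$.

\begin{lemma}\label{lem:upper}
Let $Q$ be a box of side at most $2R$, cut into small boxes, and let $X$ be a union of small boxes. Let $B:Q\to\R^2$ be constant on each small box, with $|B|\le L$. Then
\[
\sum\nu(M\cap Q)\exp\Bigl(\sum_{e\in M\cap Q}B(e)\cdot d(e)\Bigr)\le\exp\Bigl(\int_QF(B)+C_L\bigl(R^{3/2}\log R+|X|\bigr)\Bigr).
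\]
The sum is over the sets $M\cap Q$, where $M$ is a matching covering $Q\setminus X$.

Suppose that $B\in\cH(u)$ is constant and that $Q'\subset Q$ is a union of small boxes. Restricting the sum to $|d(M\cap Q')-|Q'|u|\ge s|Q'|$ improves the bound by a factor $4e^{-c(s)|Q'|}$, where $c(s)>0$. For $u$ in a compact subset of $\cL$ and $s\le1$, one can take $c(s)=cs^2$.
\end{lemma}

\begin{lemma}\label{lem:lower}
Let $\cK\subset\cL$ be compact. Suppose that on a box $Q$ of side $n$ the height function of $M$ is within $n^{9/10}$ of an affine function with slope $u\in\cK$. Then
\[
\sum\nu(M'\cap Q)\ge\exp\bigl(-n^2\sigma(u)-C_\cK n^{19/10}\bigr).
\]
The sum is over the $M'$ whose heights differ from those of $M$ only inside $Q$, and by at most $C_\cK n^{9/10}$.
\end{lemma}

We apply Lemma~\ref{lem:lower} in many disjoint small boxes at once, keeping $M$ elsewhere. An area $a$ left untreated costs a factor $e^{-Ca}$, where $C$ does not depend on $\cK$.

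\section{The Local Law}\label{sec:local}

In this section the weights $\tilde\nu$ are a small perturbation of $\nu$ and need not be periodic. We write $H_r(x)=r^{-1}h(rx)$ for $x\in Q_1$.

\begin{thm}\label{thm:local}
Given $u\in N^\circ$ and $\alpha,\omega>0$, there are $\delta,r_0>0$ such that the following holds for $R\ge r_0$. Suppose that
\[
|\log(\tilde\nu(e)/\nu(e))|\le\delta(r/R)^\alpha\qquad\text{for $1\le r\le2R$ and all $e$ in $Q_r$}.
\]
If $M$ is Gibbs for $\tilde\nu$ in $Q_{2R}$, then
\[
\mathbb P\Bigl(\dev(R,u)\le\delta\ \text{ and }\sup_{r_0\le r\le R}\dev(r,u)>\omega\Bigr)\le\omega.
\]
\end{thm}

The proof has three steps:
\begin{itemize}
\item showing that $H_r$ nearly minimizes the surface tension, with a polynomial error;
\item improving flatness at slopes in $\cL$;
\item controlling the scales on which the slope stays close to $u$, where $\sigma$ may be singular.
\end{itemize}

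\subsection{Approximate minimality}
Fix a compact $\cK\subset\cL$ and $L\ge1$. A \emph{test triple} $(U,\varphi,B)$ consists of a box $U\subset Q_1$, a Lipschitz field $B:U\to\R^2$ with $|B|\le L$, and a Lipschitz function $\varphi$ on $\R^2$ with $\nabla\varphi\in N$. On $U$, outside at most $L$ segments, we require $\varphi$ to be $C^2$ with $\nabla\varphi\in\cK$ and $|D^2\varphi|\le L$.

\begin{defi}
A Lipschitz function $H$ on $Q_1$ is \emph{$\eta$-minimal} for $(\cK,L)$ if every test triple with $H\le\varphi$ on $\partial U$ satisfies
\begin{equation}\label{minimal}
\int_U\bigl(B\cdot\nabla(H\vee\varphi)-F(B)\bigr)\le\int_U\sigma(\nabla\varphi)+\eta(1+\Lip B),
\end{equation}
and every test triple with $H\ge\varphi$ on $\partial U$ satisfies the same inequality with $H\wedge\varphi$.
\end{defi}

\begin{lemma}\label{lem:minimal}
Let $M$ be Gibbs in $Q_{2R}$ for weights with $|\log(\tilde\nu/\nu)|\le\gamma$. For $R\ge R_0(\cK,L)$, with probability at least $1-e^{-R}$, the function $H_R$ is $\eta$-minimal with $\eta=C_{\cK,L}(R^{-1/20}+\gamma)$.
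\end{lemma}

\begin{proof}
Normalize $h$ at a face just outside $Q_R$. Sort the height functions into classes by their values on a grid of mesh $R^{1/4}$. There are at most $\exp(CR^{3/2}\log R)$ classes, and members of a class differ by $O(R^{1/4})$. It suffices to show that a class has probability at most $\exp(-R^{39/20})$ if some member, with rescaling $H$, violates \eqref{minimal}. The inequality with $\wedge$ is symmetric.

Let $(U,\varphi,B)$ be the violating triple. We may assume that $RU$ has side at least $\sqrt R$, since otherwise \eqref{minimal} is trivial. Condition on the heights on and outside $\partial(RU)$. Let $\cA$ be the set of restrictions to $RU$ of compatible members of the class, and let $Z$ be the $\nu$-weight of all compatible height functions on $RU$.

Round $R\varphi(\cdot/R)+R^{9/20}$, and apply Lemma~\ref{lem:lower} in the small boxes that avoid $\partial(RU)$ and the exceptional segments. This gives a family $\cB$ with
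\[
\nu(\cB)\ge\exp\Bigl(-R^2\int_U\sigma(\nabla\varphi)-CR^{39/20}\Bigr).
\]
Its members are within $CR^{9/20}$ of $R\varphi(\cdot/R)$. Their common boundary values exceed those of $\cA$, so $\nu(\cA\wedge\cB)\le Z$.

The members of $\cA\vee\cB$ are within $CR^{9/20}$ of $R(H\vee\varphi)(\cdot/R)$. By \eqref{flux}, this determines $d$ on each small box up to $O(R^{19/20})$. Lemma~\ref{lem:upper}, with $B$ replaced by its values at the centres of the small boxes, gives
\[
\nu(\cA\vee\cB)\le\exp\Bigl(-R^2\int_U\bigl(B\cdot\nabla(H\vee\varphi)-F(B)\bigr)+CR^{39/20}(1+\Lip B)\Bigr).
\]
By \eqref{AD}, the conditional probability of the class is at most
\[
e^{C\gamma R^2}\nu(\cA)/Z\le e^{C\gamma R^2}\nu(\cA\vee\cB)/\nu(\cB).
\]
Since \eqref{minimal} fails, this is at most $\exp(-R^{39/20})$ when $C_{\cK,L}$ is large enough.
\end{proof}

\subsection{Improving flatness at liquid slopes}

\begin{lemma}\label{lem:improve}
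For compact $\cK_0\subset\cL$ there are $(\cK,L)$, constants $\eps_0>0$ and $C_1\ge1$, and a negative power $\vartheta$ of $2$ with the following property. Let $p\in\cK_0$ and $\eps\le\eps_0$. If $H_r$ is $\eps^6$-minimal and $\dev(r,p)\le\eps$, then $\dev(\vartheta r,p')\le\eps/2$ for some $p'$ with $|p'-p|\le C_1\eps$.
\end{lemma}

\begin{proof}
Let $\cK\subset\cL$ be a compact neighbourhood of $\cK_0$, and let $L$ be large. Consider a sequence $H^n$ satisfying the hypotheses with $\eps_n\to0$ and $p_n\to p$. Put
\[
v_n=\bigl(H^n-H^n(0)-p_n\cdot x\bigr)/\eps_n,\qquad A=D^2\sigma(p).
\]
Then $|v_n|\le1$ and $\Lip v_n\le C/\eps_n$. We claim that a subsequence converges uniformly on $Q_{1/2}$ to a solution $v$ of $\tr(AD^2v)=0$. Such a solution has $|\nabla v(0)|\le C_1$ and $|v(x)-\nabla v(0)\cdot x|\le C_1|x|^2$, with $C_1$ depending only on $\cK_0$. The lemma then follows by contradiction, with $\vartheta\le1/(8C_1)$ and $p_n'=p_n+\eps_n\nabla v(0)$.

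Let $\psi$ be smooth with bounded derivatives, and suppose that $v_n\le\psi$ on $\partial U$. Put $f=(v_n-\psi)_+1_U$. In \eqref{minimal} take
\[
\varphi=H^n(0)+p_n\cdot x+\eps_n\psi,\qquad B=\nabla\sigma(\nabla\varphi)+\eps_n\xi,
\]
where $\xi$ is a Lipschitz field with $|\eps_n\xi|\le C$. By (F1), $B\cdot\nabla\varphi-F(B)\ge\sigma(\nabla\varphi)-C\eps_n^2|\xi|^2$. Integrating by parts and dividing by $\eps_n^2$ gives
\begin{equation}\label{energy}
\int\xi\cdot\nabla f\le\int\tr\bigl(D^2\sigma(\nabla\varphi)D^2\psi\bigr)f+C\int|\xi|^2+C_\psi\eps_n^4(1+\eps_n\Lip\xi).
\end{equation}

First take $\xi=0$, and suppose that $\tr(AD^2\psi)\le-c<0$ on $U$. Then $\int f=O(\eps_n^4)$. The Lipschitz bound gives $\eps_n^2(\max f)^3\le C\int f$, so $\max f\to0$. Adding a constant and a small concave quadratic to $\psi$, we obtain
\begin{equation}\label{maxprinc}
\max_U(v_n-\psi)\le\max_{\partial U}(v_n-\psi)+o(1)\qquad\text{if }\tr(AD^2\psi)\le0\text{ on }U.
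\end{equation}
The error is uniform in $U$. The symmetric statement holds for minima.

Next take $U=Q_1$, with $\psi=-2$ on $Q_{3/4}$ and $\psi=1$ on $\partial Q_1$. Let $\beta$ be an even mollifier of radius $\eps_n^2$, put $g=\beta*f$, and take $\xi=c\,\beta*\nabla g$ with $c$ small. Then $\Lip\xi\le C\eps_n^{-3}$, so \eqref{energy} gives $\int|\nabla g|^2\le C$. Also $g=v_n+2+O(\eps_n)$ on $Q_{3/4}$.

For $x\in Q_{1/2}$ and small $s$, the Cauchy--Schwarz inequality gives
\[
\int_s^{\sqrt s}\bigl(\operatorname{osc}_{x+\partial Q_t}g\bigr)^2\,\frac{dt}t\le C.
\]
So one of these oscillations is at most $C|\log s|^{-1/2}$. By \eqref{maxprinc} with $\psi=0$, the oscillation of $v_n$ on $x+Q_s$ is at most $C|\log s|^{-1/2}+o(1)$. A subsequence therefore converges uniformly on $Q_{1/2}$ to a continuous function $v$. By \eqref{maxprinc}, $v$ is a viscosity solution of $\tr(AD^2v)=0$, and hence a classical one.
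\end{proof}

\subsection{Slopes close to $u$}
Fix $u\in N^\circ$, and take $\omega$ so small that $\{p:0<|p-u|\le2\omega\}\subset\cL$.

\begin{lemma}\label{lem:IL}
There is $\eps_*\in(0,\omega)$ such that the following holds. Let $H$ be a minimizer on $Q_1$, and put $v=H-H(0)-u\cdot x$. If $|v|\le\eps_*$, then $H$ is differentiable at $0$ and $|v(x)|\le\omega|x|$ on $Q_1$.
\end{lemma}

\begin{proof}
For small $\eps_*$, no segment of the kind in (F4) meets $Q_{1/2}$. This gives differentiability.

Suppose that a smooth $\varphi$ touches $H$ from above at an interior point where $\nabla\varphi\in\cL$. Then $\tr(D^2\sigma(\nabla\varphi)D^2\varphi)\ge0$ there. Otherwise we could make the contact strict, lower $\varphi$ slightly and replace $H$ locally by $H\wedge\varphi$. By convexity and integration by parts, this would decrease $\int\sigma(\nabla H)$. The opposite inequality holds for contact from below.

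Put $g(t)=t-t^{3/2}/6$ and
\[
\Phi(x,y)=v(x)-v(y)-\tfrac\omega2g(|x-y|)-3\eps_*(|x|^2+|y|^2).
\]
It suffices to prove $\Phi\le0$ on $Q_1\times Q_1$. A positive maximum would be interior, with $t=|x-y|>0$. Since $v$ is Lipschitz, it would satisfy $\eps_*(|x|^2+|y|^2)\le Ct$. With $e=(x-y)/t$, put
\[
p=\tfrac\omega2g'(t)e+6\eps_*x,\qquad q=\tfrac\omega2g'(t)e-6\eps_*y.
\]
Then $|p|,|q|\in[\omega/8,\omega]$ and $|p-q|\le C\sqrt{\eps_*t}$.

Apply the theorem on sums \cite[Theorem 3.2]{CIL}, with parameter $t/(4\omega)$. It gives symmetric matrices $X,Y$ such that $(p,X+6\eps_*I)$ is in the closed superjet of $v$ at $x$, and $(q,Y-6\eps_*I)$ is in the closed subjet at $y$. Its matrix inequality yields
\[
X\le Y,\qquad\|Y\|\le C/t,\qquad(X-Y)e\cdot e\le-ct^{-1/2},
\]
the last because $g''(t)=-t^{-1/2}/8$. The matrix $D^2\sigma(u+\cdot)$ is Lipschitz and uniformly positive on the annulus containing $p$ and $q$. Subtracting the two viscosity inequalities gives
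\[
0\le-ct^{-1/2}+C\sqrt{\eps_*}\,t^{-1/2}+C\eps_*.
\]
The constants do not depend on $\eps_*$, and $t\le3$. This is a contradiction for small $\eps_*$.
\end{proof}

\begin{lemma}\label{lem:step}
For every $\eps>0$ there are $(\cK,L)$ and $\eta>0$ with the following property. Suppose that $r\ge1/\eta$, that $H_r$ is $\eta$-minimal, and that $\dev(r,u)\le\eps_*$. Then there are $j\ge1$ and $p$ with $|p-u|\le\omega$ such that
\[
\dev(2^{-j}r,p)\le\eps,\qquad\dev(2^{-i}r,u)\le2\omega\quad(0\le i\le j).
\]
\end{lemma}

\begin{proof}
Otherwise take counterexamples $H^n$ with $\eta_n\to0$, $L_n\to\infty$ and $\cK_n$ exhausting $\cL$. Normalize them at $0$ and pass to a uniform limit $H$. We show that $H$ is a minimizer.

Let $\varphi$ have gradient in $N$ and agree with $H$ on $\partial Q_1$. We can approximate $\varphi$, uniformly and in the value of $\int_{Q_1}\sigma(\nabla\varphi)$, by piecewise affine functions with slopes in $\cL$. To do so, extend $\varphi$ to the plane, contract it towards $u\cdot x$, mollify, interpolate on a fine triangulation and add a small generic linear function. Raise the approximations slightly, so that they exceed $H$ on $\partial Q_1$.

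For fixed $B$, the left side of \eqref{minimal} is continuous under uniform convergence of uniformly Lipschitz functions. Passing to the limit and taking the supremum over $B$ gives $\int\sigma(\nabla(H\vee\varphi))\le\int\sigma(\nabla\varphi)$. The same holds for $H\wedge\varphi$. Adding the two inequalities gives $\int\sigma(\nabla H)\le\int\sigma(\nabla\varphi)$.

By Lemma~\ref{lem:IL}, $H$ satisfies the two displayed bounds strictly, with $p=\nabla H(0)$ and some $j$. So $H^n$ satisfies them for large $n$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Apply Lemma~\ref{lem:improve} with $\cK_0=\{\eps_*/8\le|p-u|\le2\omega\}$. Then apply Lemma~\ref{lem:step} with
\[
\eps=\min\{\eps_0/4,\ \eps_*/(32C_1),\ \vartheta\omega/4\},
\]
and take $(\cK,L)$ large enough for both lemmas. Consider the scales $r=2^{-i}R\ge r_0$, and put $\eta_r=C(r^{-1/20}+\delta(r/R)^\alpha)$. Take $r_0\ge1/\eta$ large and $\delta\le\eps_*$ small. Then, uniformly in $R$, we have $\eta_r\le\eta$ and $\sum_r\eta_r^{1/6}\le\eps$. By Lemma~\ref{lem:minimal}, with probability at least $1-\omega$, every $H_r$ is $\eta_r$-minimal. Assume this, and assume $\dev(R,u)\le\delta$.

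Apply Lemma~\ref{lem:step} at scale $R$. If the resulting slope has $|p-u|\le\eps_*/4$, then $\dev(2^{-j}R,u)\le\eps_*$ and we apply the lemma again. We continue until we pass below $r_0$, or reach a scale $r_1$ and a slope $p_1$ with
\[
\dev(r_1,p_1)\le\eps,\qquad\eps_*/4\le|p_1-u|\le\omega.
\]
All real scales $r$ passed so far have $\dev(r,u)\le4\omega$.

In the second case put $r_{j+1}=\vartheta r_j$, $a_1=\eps+\eta_{r_1}^{1/6}$ and $a_{j+1}=a_j/2+\eta_{r_{j+1}}^{1/6}$, for as long as the scales are at least $r_0$. Then $\sum a_j\le4\eps$. By induction, Lemma~\ref{lem:improve} gives slopes with $\dev(r_j,p_j)\le a_j$ and $|p_{j+1}-p_j|\le C_1a_j$. They remain in $\cK_0$ because $4C_1\eps\le\eps_*/8$. For $r\in[r_{j+1},r_j]$ we obtain
\[
\dev(r,u)\le a_j/\vartheta+\sqrt2\,|p_j-u|\le4\omega.
\]
Replacing $\omega$ by $\omega/4$ completes the proof.
\end{proof}

\section{Gibbs Measures with an Asymptotic Slope}\label{sec:gibbs}

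We return to the periodic weights $\nu$. A measure on perfect matchings of $G$ has \emph{asymptotic slope} $u$ if $\dev(r,u)\to0$ almost surely as $r\to\infty$.

\begin{thm}\label{thm:liouville}
For $u\in N^\circ$, every Gibbs measure with asymptotic slope $u$ equals $\mu_u$.
\end{thm}

The steps of the proof are:
\begin{itemize}
\item bounding the effect of removing nearby vertices;
\item bounding the effect of removing two distant vertices;
\item moving the arguments of the coupling function to the boundary.
\end{itemize}

Put $\Lambda=Q_R$. For a perfect matching $M$ of $G$, let $D=D(M)$ be the subgraph induced by the vertices of $\Lambda$ that $M$ matches within $\Lambda$. Call $D$ \emph{$\delta$-flat} if it arises from some $M$ with $\dev(R,u)\le\delta$. Write $Z=Z(D)$, and let $Z(X)$ now denote the partition function of $D$ with the vertex set $X$ removed.

In this section $D$ is $\delta$-flat, and $o(\cdot)$ refers to letting first $R\to\infty$ and then $\delta\to0$, uniformly in $D$. Choose $u'\in\cL$ with $|u'-u|\le\delta$. By Lemma~\ref{lem:glue}, the boundary heights can be joined to a rounding of $u'\cdot x$ across a layer of width $C\delta R$. Lemma~\ref{lem:lower} then gives
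\begin{equation}\label{Zlower}
Z\ge\exp\bigl(-|\Lambda|\sigma(u)-o(R^2)\bigr).
\end{equation}
The value of $d$ on a matching depends only on which vertices it covers. So by \eqref{flux}, a perfect matching $M'$ of $D\setminus X$ has
\begin{equation}\label{moment}
d(M')=|\Lambda|u+o(R^2)+\sum_{\text{white }w\in X}w^\perp-\sum_{\text{black }b\in X}b^\perp.
\end{equation}

\subsection{Removing nearby vertices}
A \emph{$\rho$-dipole} is a pair $\{w,b\}$ of opposite colours with $b\in w+Q_\rho$.

\begin{lemma}\label{lem:dipole}
There are constants $L,C$ such that the following holds for each small $\kappa>0$, with $\rho=\kappa R$, once $\delta$ is small and $R$ is large. If $X\subset Q_{2R/3}$ is one $\rho$-dipole, or two $\rho$-dipoles at distance at least $4L\rho$, then $Z(X)\le e^{C\rho}Z$.
\end{lemma}

\begin{proof}
Cut $\Lambda$ into boxes $Q'$ of side between $\rho$ and $2\rho$. Call a perfect matching $M'$ of $D\setminus X$ \emph{regular} if $|d(M'\cap Q')-|Q'|u|\le|Q'|/L$ for all $Q'$. For $B\in\cH(u)$ we have $F(B)-B\cdot u=-\sigma(u)$. So by Lemma~\ref{lem:upper}, \eqref{Zlower} and \eqref{moment}, the irregular matchings have total weight at most $Z$.

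We show that in a regular $M'$, each dipole $\{w,b\}$ is joined by an augmenting path of length at most $C\rho$, lying within $O(1)$ of $w+Q_{L\rho}$. Flipping these paths gives a perfect matching of $D$. This map changes weights by at most $e^{C\rho}$ and is at most $e^{C\rho}$-to-one, so the lemma follows.

Let $M_1,\dots,M_p$ be periodic perfect matchings that together use every edge. The height function of $M'$ is single-valued around the dipole. By \eqref{row}, on $w+\partial Q_{L\rho}$ it is within $C\rho$ of an affine function of slope $u$, with $C$ independent of $L$. The same bound holds for the heights of $M_i$ on $w+\partial Q_{3\rho}$, after adding an integer. So for $L$ large, Lemma~\ref{lem:glue} gives matchings $M_i'$ equal to $M_i$ in $w+Q_{3\rho}$ and to $M'$ outside $w+Q_{L\rho}$.

All the $M_i'$ restrict to perfect matchings of one set $T$ of $O(\rho^2)$ vertices, and $M'$ restricts to a perfect matching of $T\setminus\{w,b\}$. Their average $\pi$ has total mass $1$ at every vertex of $T$, and mass at least $1/p$ on every edge in $w+Q_{3\rho}$.

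Let $S=w+Q_{2\rho}$. It contains the same number $n_0\asymp\rho^2$ of vertices of each colour. For a set $A\subset T$ of white vertices, let $\cN(A)$ be its set of neighbours in $T$, and put $a=|A\cap S|$. The difference $|\cN(A)|-|A|$ is the $\pi$-mass of the edges leaving $A\cup\cN(A)$. Hence
\begin{equation}\label{expand}
|\cN(A)|-|A|\ge c\min(a,n_0-a)^{1/2}.
\end{equation}
Here we used the isoperimetric inequality in a square of $\Z^2$. It transfers to $G$ because vertices with equal or adjacent positions are joined by paths of bounded length.

Put $A_0=\{w\}$. As long as $b\notin\cN(A_t)$, let $A_{t+1}$ consist of $w$ and the $M'$-partners of $\cN(A_t)$. These sets increase, and $|A_{t+1}|=|\cN(A_t)|+1$. Up to time $c\rho$ they lie in $S$ and have size at most $n_0/2$, so \eqref{expand} gives $|A_t|\ge ct^2$. After that, they gain at least $c\rho$ vertices at each step until $|A_t\cap S|>3n_0/4$. As $|T|=O(\rho^2)$, this happens by time $C\rho$, unless $b$ has been reached.

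The same argument from $b$, with the colours exchanged, reaches either $w$ or more than $3n_0/4$ black vertices of $S$. If neither search reaches its target, an edge of $M_0$ joins the two sets. In every case there is a walk from $w$ to $b$ of length $O(\rho)$ whose steps from black to white use $M'$. Erasing loops gives the augmenting path.
\end{proof}

\subsection{Removing distant vertices}
Put $\tau(y)=\max_{B\in\cH(u)}B\cdot y$. This is the derivative of $\sigma$ at $u$ in the direction $y$.

\begin{lemma}\label{lem:monomer}
For every $\eps>0$, if $\delta$ is small and $R$ is large, then
\[
|K_D^{-1}(w,b)|\le Z(w,b)/Z\le\exp\bigl(\tau(b^\perp-w^\perp)+\eps R\bigr)\qquad\text{for all }w,b\in Q_{R/2}.
\]
\end{lemma}

\begin{proof}
The first inequality is \eqref{cramer}. Choose $t>0$ so small that every unit vector $n$ satisfies
\[
u+tn\in\cL,\qquad\sigma(u+tn)-\sigma(u)\le t\bigl(\tau(n)+\eps/4\bigr).
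\]
Let $\rho=\kappa R$, with $\kappa$ small compared with $\eps t$, and put $k=\lfloor t\rho/2\rfloor$. If $|b-w|\le10L\rho$, apply Lemma~\ref{lem:dipole} with $10L\kappa$ in place of $\kappa$. So assume $|b-w|>10L\rho$.

Put $S_w=w+Q_\rho$ and $S_b=b+Q_\rho$. Consider the matchings of $D$ whose uncovered vertices all lie in $S_w\cup S_b$. Let $Y_j$ be the total weight of those having $j$ more uncovered black vertices than uncovered white vertices in $S_w$. We claim that
\begin{equation}\label{concave}
Z(w,b)\,Y_j\le e^{C\rho}Z\,Y_{j-1}\qquad(j\ge2).
\end{equation}

Let $M'$ be counted by $Z(w,b)$ and $M''$ by $Y_j$. In their symmetric difference, direct the edges of $M'$ from black to white and those of $M''$ from white to black. A path starts at $w$ or at a black vertex missed by $M''$. It ends at $b$ or at a white vertex missed by $M''$. In $S_w$, starts outnumber ends by $j+1$, so at least three paths go from $S_w$ to $S_b$. One of them avoids $w$ and $b$, and so runs from a black $b'\in S_w$ to a white $w'\in S_b$.

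Exchange $M'$ and $M''$ along this path. The new pair is counted by $Z(w,b',w',b)\,Y_{j-1}$. The exchange preserves the product of the weights, and can be undone once $b'$ is known. Summing over $b',w'$ and applying Lemma~\ref{lem:dipole} proves \eqref{concave}. Therefore
\begin{equation}\label{telescope}
\log\frac{Z(w,b)}Z\le C\rho+\frac1{k-1}\log\frac{Y_1}{Y_k}.
\end{equation}

We next bound $Y_1$ from above. Measure positions from $w$, and sum them over $S_w$ with opposite signs for the two colours. The sum over all vertices is $0$. The sum over covered vertices is $O(\rho^2)$, since each dimer inside $S_w$ contributes $O(1)$ and each of the $O(\rho)$ dimers leaving it contributes $O(\rho)$. The same holds in $S_b$. For a matching counted by $Y_1$, the two sums in \eqref{moment} therefore contribute $O(\rho^2+R)$ together. Lemma~\ref{lem:upper} gives
\begin{equation}\label{Yone}
Y_1\le\exp\bigl(-|\Lambda|\sigma(u)+C\rho^2+o(R^2)\bigr).
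\end{equation}

To bound $Y_k$ from below, let $n$ be the unit vector in the direction $b^\perp-w^\perp$. Let $h_0$ be a rounding of $u'\cdot x$, and let $g$ be a rounding of $u'\cdot x+tn\cdot(x-w)+k/2$. Put $h_1=(g\vee h_0)\wedge(h_0+k)$. Up to bounded errors, $h_1$ has slope $u'+tn$ in a band of width $k/t\le\rho/2$ along the line through $w$ and $b$. Outside the band it defines the same matching as $h_0$.

Use the matching of $h_1$ on the part of the band between $w$ and $b$, and that of $h_0$ elsewhere. Delete the edges in the boxes $w+Q_{\rho/2}$ and $b+Q_{\rho/2}$, and join to the boundary of $D$ as for \eqref{Zlower}. The band carries $k$ extra units of white-to-black flow out of $S_w$, so this matching is counted by $Y_k$. Apply Lemma~\ref{lem:lower} in the small boxes that avoid $S_w$, $S_b$, the sides of the band and the boundary layer. The part of the band that we used has area $k|b-w|/t$, so
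\begin{equation}\label{Yk}
Y_k\ge\exp\Bigl(-|\Lambda|\sigma(u)-k|b-w|\bigl(\tau(n)+\eps/4\bigr)-C\rho^2-o(R^2)\Bigr).
\end{equation}

By \eqref{telescope}, \eqref{Yone} and \eqref{Yk},
\[
\log\bigl(Z(w,b)/Z\bigr)\le\tau(b^\perp-w^\perp)+\eps R/2+C\kappa R/t+o(R).
\]
The constant $C$ does not depend on $\kappa$ or $t$, so our choice of $\kappa$ proves the lemma.
\end{proof}

\subsection{Moving the vertices to the boundary}
Let $\Theta$ be the finite set of angles in (F2), together with $0$.

\begin{lemma}\label{lem:spectrum}
For every $s>0$ there is $c>0$ such that the following holds. Fix $w$, $b$ and $\eps>0$, and let $\delta$ be small and $R$ large. Then
\[
K_D^{-1}(w+x,b+x)=\int e^{\ii\zeta\cdot x^\perp}\,dm(\zeta)+O(e^{-cR})\qquad(x\in\Z^2,\ |x|\le cR).
\]
Here $m$ is a complex measure on $(\mathbb C/2\pi\Z)^2$ that is supported within $s$ of $\Theta-\Theta$ and has total variation at most $e^{\eps R}$.
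\end{lemma}

\begin{proof}
By compactness, there is $\eta\in(0,s/4)$ such that $|P(e^{B+\ii\zeta})|\ge\eta$ whenever
\[
\operatorname{dist}(B,\cH(u))\le\eta,\qquad|\operatorname{Im}\zeta|\le\eta,\qquad\operatorname{dist}(\operatorname{Re}\zeta,\Theta)\ge s/8.
\]
Let $\eps'$ be small compared with $\eta$ and $\eps$. We choose a compact set $\cH'$ within Hausdorff distance $\eps'$ of $\cH(u)$. If $\cH(u)$ has interior, take $\cH'$ inside the interior. Otherwise take $\cH'=\{\nabla\sigma(p)\}$, with $p\in\cL$ close to $u$. By (F2), $1/P$ is uniformly integrable for $B\in\cH'$, and $\Gamma=\Gamma_B$ does not depend on $B\in\cH'$. Write
\[
\Gamma(w',b')=e^{B\cdot(b'^\perp-w'^\perp)}g_B(w',b').
\]
The functions $g_B$ are bounded by a constant $C'$, which may depend on $\eps'$ but not on $R$.

Put $E=K_D^{-1}-\Gamma$. Then $KE=EK=0$ inside $Q_{R/2}$, and by Lemma~\ref{lem:monomer} we may assume that $|E(w',b')|\le C'e^{\tau(b'^\perp-w'^\perp)+\eps'R}$ there. Let $\chi$ be multiplication by the indicator of $Q_{R/4}$. Then
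\[
\chi E\chi=\Gamma K\chi E\chi K\Gamma=\Gamma\,[K,\chi]\,E\,[\chi,K]\,\Gamma.
\]
So $E(w+x,b+x)$ is a sum, with bounded coefficients, of $O(R^2)$ terms
\[
\Gamma(w+x,b_1)\,E(w_1,b_2)\,\Gamma(w_2,b+x),
\]
where the edges $w_1b_1$ and $w_2b_2$ cross $\partial Q_{R/4}$.

For each term separately, choose $B\in\cH'$ to maximize $B\cdot(b_2^\perp-w_1^\perp)$. The exponential factors in the two copies of $\Gamma$ have a product that does not depend on $x$. It is at most $Ce^{-B\cdot(b_2^\perp-w_1^\perp)}$, which cancels the growth of $E$ up to $e^{C\eps'R}$. Hence the term equals
\begin{equation}\label{term}
a\;g_B(w+x,b_1)\,g_B(w_2,b+x),\qquad|a|\le C'e^{C\eps'R},
\end{equation}
where $a$ does not depend on $x$.

By \eqref{green}, each factor $g_B$ here is the integral of an entry of $K(e^{B+\ii\theta})^{-1}$ against $e^{\ii\theta\cdot(y\mp x^\perp)}$, for some $y$ with $|y|\ge R/5$. Let $\beta$ be smooth with values in $[0,1]$, equal to $0$ within $s/8$ of $\Theta$ and to $1$ beyond distance $s/4$. Deform the torus to
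\[
\zeta=\theta+\ii\eta\beta(\theta)\,y/|y|.
\]
The moving part meets no zero of $P$, so the integral is unchanged by Stokes' theorem. On the new contour $|e^{\ii\zeta\cdot y}|=e^{-\eta\beta|y|}$. For $|x|\le R/10$, the part with $\beta=1$ contributes $O(e^{-\eta R/10})$. The rest is the integral of $e^{\mp\ii\zeta\cdot x^\perp}$ against a measure of total variation at most $C'$, supported within $s/2$ of $\Theta$.

Substitute this into \eqref{term} and sum. We obtain a measure $m$ with the required support and total variation at most $C'R^2e^{C\eps'R}$. The error is at most $C'R^2e^{C\eps'R+s|x|-\eta R/10}$. This proves the lemma, with $c$ depending only on $\eta$ and $s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:liouville}]
Let $\mu$ be such a measure, and fix edges $e_1,\dots,e_k$. For $y=x^\perp\in\Z^2$, let $I_y$ be the indicator that $M$ contains all the edges $e_i+x$. Put $p(y)=\mathbb E_\mu I_y$ and $p_D(y)=\mathbb E_\mu[I_y\mid D]$. Let $\Theta_k$ be the finite set of sums of $k$ elements of $\Theta-\Theta$. We first show that $p$ is a trigonometric polynomial.

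Given $D$, the matching on $D$ has the dimer law. By \eqref{det} and Lemma~\ref{lem:spectrum}, for every $s>0$ there is $c>0$ with the following property. For any $\eps>0$, if $\delta$ is small, $R$ is large and $D$ is $\delta$-flat, then
\[
p_D(y)=\int e^{\ii\zeta\cdot y}\,dm(\zeta)+O(e^{-cR})\qquad(|y|\le cR),
\]
where $m$ is supported within $s$ of $\Theta_k$ and has total variation at most $e^{\eps R}$.

Put $T=cR/(4s)$. Let $\zeta$ be in the support of $m$, and let $\theta$ be real and at distance at least $3s$ from $\Theta_k$. Poisson summation gives
\[
\Bigl|\sum_{y\in\Z^2}e^{\ii(\zeta-\theta)\cdot y-|y|^2/(2T)}\Bigr|\le CTe^{-s^2T}.
\]
The terms with $|y|>cR$ have modulus at most $e^{-s|y|}$. Choosing $\eps$ small compared with $cs$, we obtain
\[
\sum_{|y|\le cR}p_D(y)\,e^{-|y|^2/(2T)}e^{-\ii\theta\cdot y}\longrightarrow0\qquad(R\to\infty),
\]
uniformly over these $\theta$ and over $\delta$-flat $D$.

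Integrate against a smooth function $\psi(\theta)$ supported at distance at least $3s$ from $\Theta_k$, and take expectations. The Fourier coefficients $\hat\psi$ are summable, $0\le p_D\le1$, and $D$ is $\delta$-flat with probability tending to $1$. Hence $\sum_y\hat\psi(y)p(y)=0$. As $s$ is arbitrary, the distribution with Fourier coefficients $p$ is supported on the finite set $\Theta_k$. So $p$ is a finite sum of polynomials times exponentials. Since $p$ is bounded,
\[
p(y)=\sum_{\theta\in\Theta_k}c_\theta e^{\ii\theta\cdot y}.
\]

It remains to find the coefficients. Letting $R\to\infty$ in Theorem~\ref{thm:local} shows that every translate of $\mu$ gives probability at least $1-\omega$ to the event $\{\sup_{r\ge r_0}\dev(r,u)\le\omega\}$, with the same $r_0=r_0(\omega)$. This event is closed. So any limit of the averages of the translates of $\mu$ over large boxes has asymptotic slope $u$. Such a limit is a translation invariant Gibbs measure, all of whose ergodic components have slope $u$. By (F3) it is $\mu_u$. In particular $c_0=\mathbb E_{\mu_u}I_0$.

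For $\theta\ne0$, let $S_n(z)$ be the average of $e^{-\ii\theta\cdot y}I_{z+y}$ over $y\in Q_n\cap\Z^2$. As $n\to\infty$, $|\mathbb E_\mu S_n(z)|\to|c_\theta|$ uniformly in $z$. Averaging over $z$ gives
\[
|c_\theta|\le\liminf_n\mathbb E_{\mu_u}|S_n(0)|=0,
\]
because $\mu_u$ is mixing. Thus $p(0)=c_0$ for every finite set of edges, and $\mu=\mu_u$.
\end{proof}

\section{General Regions and the $q^{\mathrm{vol}}$ Weighting}\label{sec:regions}

Let $D_n$ be finite subgraphs of $G$ that have perfect matchings, and let $\nu_n$ be positive weights on them. Let $M_n$ be the random matching of $D_n$, with height function $h_n$. Let $x_n\in\Z^2$ satisfy $x_n/n\to x_0$. We make two assumptions.

\begin{itemize}
\item[(A1)] For some $c,C,\alpha>0$, the graph $D_n$ contains the part of $G$ in $x_n+Q_{cn}$, and
\[
|\log(\nu_n(e+x_n)/\nu(e))|\le C(r/n)^\alpha\qquad\text{for $1\le r\le cn$ and all $e$ in $Q_r$}.
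\]
\item[(A2)] The functions $n^{-1}(h_n(nx)-h_n(nx_0))$ converge in probability, uniformly near $x_0$, to a deterministic function $\mathfrak h$. It is differentiable at $x_0$, and $u=\nabla\mathfrak h(x_0)\in N^\circ$.
\end{itemize}

When $\nu_n=\nu$, (A1) says only that $x_0$ is an interior point. For simply connected regions whose shapes and boundary heights converge, the convergence in (A2) is the variational principle \cite{CKP,KOS,She,Kuc}. Gaseous slopes are allowed in (A2), including at points on the edge of a gaseous facet.

\begin{thm}\label{thm:main}
Under \textup{(A1)} and \textup{(A2)}, the law of $M_n-x_n$ converges to $\mu_u$.
\end{thm}

\begin{thm}\label{thm:coupling}
Suppose also that $G$ is the square lattice, with any period, and that $D_n$ is simply connected. Let $K_n$ be the Kasteleyn matrix of $D_n$ with the weights $\nu_n$ and the signs of $K$. Then for every white vertex $w$ and black vertex $b$,
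\[
\lim_{n\to\infty}K_n^{-1}(w+x_n,b+x_n)=K_u^{-1}(w,b).
\]
\end{thm}

For the $q^{\mathrm{vol}}$ weighting, give a tiling the weight $\nu(M)q^{\int h}$, with $q=e^{\gamma/n}$ and $\gamma\in\R$. Up to an affine change, $\int h$ is the volume used in \cite{CY}. By the variational principle, the rescaled heights concentrate near the minimizers of $\int(\sigma(\nabla\mathfrak h)-\gamma\mathfrak h)$ with the given boundary values; see also \cite{KO}.

\begin{cor}\label{cor:aztec}
Let $D_n$ be the Aztec diamond of size $n$, with any doubly periodic weights $\nu$ and the factor $q^{\mathrm{vol}}$. Suppose that a minimizer $\mathfrak h$ is $C^1$ near an interior point $x_0$, with $u=\nabla\mathfrak h(x_0)\in N^\circ$. Then the conclusions of Theorems~\ref{thm:main} and~\ref{thm:coupling} hold, the latter in the gauge \eqref{gauge} below.
\end{cor}

\subsection{Proof of Theorem~\ref{thm:main}}
Let $\mu$ be a subsequential limit of the laws of $M_n-x_n$. By (A1), it is a Gibbs measure for $\nu$. Fix $\omega>0$, take $\delta$ and $r_0$ from Theorem~\ref{thm:local}, and put $R=\kappa n$.

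For small $\kappa$, (A1) gives the hypothesis of that theorem on the weights, and (A2) gives $\dev(R,u)\le\delta$ with probability tending to $1$. Hence
\[
\mu\Bigl(\sup_{r\ge r_0}\dev(r,u)\le\omega\Bigr)\ge1-\omega.
\]
As $\omega$ is arbitrary, $\mu$ has asymptotic slope $u$. Theorem~\ref{thm:liouville} gives $\mu=\mu_u$.\qed

\subsection{Proof of Theorem~\ref{thm:coupling}}
Translate $x_n$ to the origin. We use induction on the graph distance $2k+1$ from $w$ to $b$. The case $k=0$ follows from \eqref{det} and Theorem~\ref{thm:main}.

For $k\ge1$, take a shortest lattice path $w=w_0,b_1,w_1,\dots,w_k,b_{k+1}=b$ with at most one turn. By \eqref{det} for the edges $w_ib_{i+1}$, the determinant of
\[
\bigl(K_n^{-1}(w_i,b_j)\bigr)_{0\le i\le k,\ 1\le j\le k+1}
\]
converges to the same determinant for $K_u^{-1}$. By induction, so does every entry other than $K_n^{-1}(w,b)$. It therefore suffices to show that the limiting cofactor of this entry is not zero.

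Up to a nonzero factor, the cofactor is the $\mu_u$-probability of the edges $w_1b_1,\dots,w_kb_k$. These dominos lie along one row and one column. They extend to a tiling of the plane that uses horizontal dominos in one half-plane and vertical dominos in the other. By Lemma~\ref{lem:glue}, they can be completed inside any sufficiently large box whose boundary heights are sufficiently close to slope $u$. By the ergodic theorem, such boundary heights have positive $\mu_u$-probability. The Gibbs property now shows that the cofactor is not zero.\qed

\subsection{Proof of Corollary~\ref{cor:aztec}}
Rotating a matching around a cycle changes $\int h$ by the signed area of the cycle. By Green's formula, the volume factor is therefore produced by the edge weights
\begin{equation}\label{gauge}
\nu_n(e+x_n)=\nu(e)\exp\Bigl(\pm\frac\gamma n\int_e y_1\,dy_2\Bigr).
\end{equation}
Here $e$ is oriented from white to black, and the sign is fixed by the convention for heights. These weights satisfy (A1) with $\alpha=1$.

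The function $\sigma$ is strictly convex on every segment in $N$ with an endpoint in $N^\circ$. So all minimizers have the same gradient near $x_0$, and (A2) holds.\qed

\appendix
\section{Proofs of the Partition Function Estimates}

Let $A_n(B,\theta)$ be the Kasteleyn matrix of the torus $G/n\Z^2$, with each edge multiplied by $e^{(B+\ii\theta)\cdot d(e)}$. By the Fourier transform, it is unitarily equivalent to
\begin{equation}\label{torus}
\bigoplus_{j\in(\Z/n\Z)^2}K\bigl(e^{B+\ii(\theta+2\pi j/n)}\bigr).
\end{equation}

\subsection{Proof of Lemma~\ref{lem:upper}}
The sum is at most the product of the corresponding sums over the small boxes. The small boxes that touch $X$ or $\partial Q$ contribute at most $\exp(C|X|+CR^{3/2})$ in total. It remains to bound the sum for any other small box, of side $m$, by $\exp(m^2F(B)+Cm\log m)$.

There are $e^{O(m)}$ choices for the dimers that cross its boundary. After fixing them, we count perfect matchings of a subgraph that omits $O(m)$ vertices of the box. Every vertex enclosed by its cycles is covered, so Kasteleyn's theorem applies. For every $\theta$, the weighted count is thus the modulus of a minor of $A_n(B,\theta)$, where $n=m+O(1)$. The minor is obtained by deleting $r=O(m)$ rows and columns.

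Let $s_i$ be the singular values of $A_n(B,\theta)$. The minor is at most the product of all but the $r$ smallest, and hence at most $s^{-r}\prod_i(s_i+s)$ for any $s\in(0,1)$. Each block of \eqref{torus} contributes at most $|P|+Cs$ to this product. Averaging over $\theta$ bounds the logarithm of the count by
\[
Cm\log(1/s)+n^2\int\log\bigl(|P(e^{B+\ii\theta})|+Cs\bigr)\,d\theta.
\]
For small $a>0$, the integral $\int|P(e^{B+\ii\theta})|^{-a}d\theta$ is bounded uniformly in $|B|\le L$. To see this, factor $P$ in one variable, apply H\"older's inequality, and repeat for the leading coefficient. Since $\log(1+t)\le C_at^a$, the last displayed integral is at most $F(B)+Cs^a$. Taking $s=m^{-1/a}$ proves the first assertion.

For the second assertion, with $s$ now as in the statement, the restriction implies that
\[
v\cdot\bigl(d(M\cap Q')-|Q'|u\bigr)\ge s|Q'|/2
\]
for one of the four unit coordinate vectors $v$. Apply the first assertion with the field $B+tv$ on $Q'$ and $B$ elsewhere, where $0<t\le1$. By the exponential Markov inequality, the bound improves by the factor
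\[
\exp\Bigl(|Q'|\bigl(F(B+tv)-F(B)-tv\cdot u-ts/2\bigr)\Bigr).
\]
By (F1), $F(B+tv)-F(B)-tv\cdot u$ is $o(t)$, and it is $O(t^2)$ uniformly for $u$ in a compact subset of $\cL$. Take $t$ small in the first case and $t=cs$ in the second.\qed

\subsection{Proof of Lemma~\ref{lem:lower}}
We may assume that $n$ is a large integer. Put $B=\nabla\sigma(u)$. The sum of $\nu(M'\cap Q)e^{B\cdot d(M'\cap Q)}$ over the $n\Z^2$-periodic perfect matchings $M'$ is at least $|\det A_n(B,\theta)|$ for every $\theta$. Averaging the logarithm and using \eqref{torus} shows that this sum is at least $e^{n^2F(B)}$.

Cut $Q$ into boxes $Q'$ of side about $n^{9/10}$, and apply the second part of Lemma~\ref{lem:upper} with $s=n^{-1/10}$. The gain in the exponent is of order $n^{8/5}$, which exceeds the error $n^{3/2}\log n$. So at least half of the sum comes from matchings with $|d(M'\cap Q')-|Q'|u|\le s|Q'|$ for every $Q'$.

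By \eqref{row}, the heights of these matchings are within $Cn^{9/10}$ of an affine function of slope $u$. They also satisfy $d(M'\cap Q)=n^2u+O(n^{19/10})$, so their total $\nu$-weight is at least $\exp(-n^2\sigma(u)-Cn^{19/10})$. By Lemma~\ref{lem:glue}, each can be joined to $M$ across a boundary layer of width $Cn^{9/10}$. This changes weights by at most $\exp(Cn^{19/10})$ and is at most $\exp(Cn^{19/10})$-to-one.\qed

\end{document}
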